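\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\qed}{\hfill\hbox{\rule{3pt}{6pt}}}
\newcommand{\proof}{{\sc Proof. }}
\newcommand{\G}{\Gamma}
\newcommand{\Es}{E^*}
\newcommand{\Os}{O^*}
\newcommand{\one}{{\bf 1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title{ON BIPARTITE DISTANCE-REGULAR GRAPHS WHOSE IRREDUCIBLE T-MODULES
WITH ENDPOINT TWO ARE THIN}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a bipartite distance-regular graph with diameter $D$ and valency
$k\ge 3$. For a vertex $x$ let $T(x)$ be the Terwilliger algebra of $\G$ with
respect to $x$, and let $\Es_0,\ldots,\Es_D$ be its dual idempotents. An
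irreducible $T(x)$-module $W$ is {\em thin} if $\dim \Es_iW\le 1$ for all $i$,
and its {\em endpoint} is the least $i$ with $\Es_iW\ne0$. We prove that, once
$D$ exceeds an absolute constant, the following are equivalent:
(i) for all $x$, every irreducible $T(x)$-module with endpoint two is thin;
(ii) for all $x$, every irreducible $T(x)$-module is thin;
(iii) $\G$ is a hypercube, a folded cube, a doubled Odd graph or a doubled
Grassmann graph, or else $c_i=(q^i-1)/(q-1)$ $(1\le i\le D)$ for an integer
$q\ge2$. No bound on the number of modules with endpoint two is assumed. It
follows that there are at most three of them, up to isomorphism.
\end{abstract}

\section{Introduction}

In this paper we classify the bipartite distance-regular graphs of large
diameter for which the irreducible modules of the Terwilliger algebra with
endpoint $2$ are all thin. Following Curtin \cite{Cu2}, we call such graphs
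{\em $2$-thin}. Definitions are given in Section 2.

For the rest of this introduction $\G$ is a bipartite distance-regular graph
with diameter $D\ge4$ and valency $k\ge3$. The irreducible $T$-modules with
endpoint $0$ or $1$ are always thin \cite{Cu1,Eg}, so endpoint $2$ is the first
place where thinness is a restriction.

We now recall what is known about this restriction. Curtin \cite{Cu2} described
a thin module with endpoint $2$ in terms of a single local eigenvalue. He also
showed that the $2$-thin graphs with one such module, up to isomorphism, are
the almost $2$-homogeneous graphs \cite{Cu4}; see also Suzuki \cite{Su}.
MacLean and Terwilliger \cite{MT} related the case of two modules to taut
graphs, and posed several problems about it. MacLean and Miklavi\v{c}
\cite{MM} characterized this case by a linear relation among triple
intersection numbers; see also \cite{MM2}. Under other hypotheses, Collins
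\cite{Co} treated the thin graphs with $c_3=1$, and Caughman \cite{Ca2} and
Miklavi\v{c} \cite{Mi} found the intersection numbers of $\G$ when it is
$Q$-polynomial and $D\ge9$.

Here we allow any number of modules and make no further hypothesis. We prove
that there is an absolute constant $D_0$ such that, for $D\ge D_0$, the
following are equivalent:
\begin{itemize}
\item[(i)] $\G$ is $2$-thin;
\item[(ii)] all irreducible $T(x)$-modules are thin, for all vertices $x$;
\item[(iii)] $\G$ is the $D$-cube, the folded $2D$-cube, a doubled Odd graph or
a doubled Grassmann graph, or $c_i=(q^i-1)/(q-1)$ $(1\le i\le D)$ for an
integer $q\ge2$.
\end{itemize}
In particular, a $2$-thin graph of large diameter has at most three modules
with endpoint $2$, up to isomorphism. We also obtain the corresponding
classification of triangle-free distance-regular graphs.

The last item of (iii) is an intersection array rather than a graph. It is
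shared by the dual polar graphs $D_D(q)$, the Hemmeter graphs and the recent
graphs of Qiao, Xia, Ge and Koolen \cite{QXGK}. Every graph with this array
satisfies (i) and (ii). We do not compute $D_0$, and we make no claim about
smaller diameters.

The proof has three steps. We first show that $c_2,c_3,\ldots$ are very small
compared with $k$ (Section 3). Thinness then gives an approximate identity
between integers, from which we extract exact information about $c_2,c_3,c_4$
(Sections 4--6). The use of large cliques here goes back to Bose \cite{Bo}.
Finally we recover the whole array, partly by building a covering graph
(Sections 7 and 8). The equations used to build the cover are those of
Terwilliger's balanced set condition \cite{Te2}.

\section{Preliminaries}

We refer to \cite{BCN} for distance-regular graphs and to \cite{Te1} for the
Terwilliger algebra.

Let $\G$ be a distance-regular graph with vertex set $X$, distance $\partial$,
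diameter $D$ and intersection numbers $p^h_{ij},a_i,b_i,c_i,k_i$. We write
$\G_i(x)$ for the set of vertices at distance $i$ from $x$, put
$\G(x)=\G_1(x)$, and write $\G_{\le i}(x)$ for the ball of radius $i$. We use
the following standard facts without comment. The $c_i$ are nondecreasing,
$c_i\le b_i$ for $i\le D/2$, $k_hp^h_{ij}=k_ip^i_{hj}$, and
$$
 p^j_{i,i+j}=\frac{b_jb_{j+1}\cdots b_{i+j-1}}{c_1c_2\cdots c_i},\qquad
 p^i_{2,i-2}=\frac{c_ic_{i-1}}{c_2}.
$$
For an integer $q\ge0$ we put $[i]=1+q+\cdots+q^{i-1}$.

We regard $V=\CC^X$ as the space of functions on $X$, with the standard inner
product. The characteristic function of $Y\subseteq X$ is $\chi_Y$, and
$\sum f$ is the sum of the values of $f$. Let $A_i$ be the distance matrices and
$A=A_1$. Fix $x\in X$, put $\one_i=\chi_{\G_i(x)}$, and let $\Es_i$ be
multiplication by $\one_i$. The {\em Terwilliger algebra} $T=T(x)$ is generated
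by $A$ and the $\Es_i$. The space $V$ is an orthogonal direct sum of irreducible
$T$-modules. A $T$-module $W$ is {\em thin} if $\dim\Es_iW\le1$ for all $i$.
The {\em endpoint} of $W$ is the least $i$ with $\Es_iW\neq0$.

Now assume $\G$ is bipartite, so that $b_i+c_i=k$. Then $A=L+R$, where
$L=\sum_i\Es_{i-1}A\Es_i$ and $R=L^t$. If $W$ is thin and irreducible with
endpoint $r$, then
\begin{equation}\label{inj}
 L \hbox{ is injective on } \Es_iW \qquad (i>r),
\end{equation}
since otherwise $\sum_{j\ge i}\Es_jW$ would be a proper nonzero submodule.

\begin{notation}\label{N1}
Let $\G$ be a bipartite distance-regular graph with $D\ge4$ and $k\ge3$. Assume
that $\G$ is {\em $2$-thin}: for all $x\in X$, every irreducible $T(x)$-module
with endpoint $2$ is thin. Write $u\sim w$ if $\partial(u,w)=2$, and let
$\Delta$ be the graph $(X,\sim)$. Given a base vertex $x$, put
$\Sigma=\G_2(x)$. For $u\in\Sigma$ and $Y\subseteq\Sigma$ put
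$$
 u^\perp=\{w\in\Sigma\mid \partial(u,w)\le2\},\qquad
 Y^\perp=\bigcup_{u\in Y}u^\perp .
$$
Put $H=\Es_2(I+A_2)\Es_2$ and $U=\{v\in\Es_2V\mid Lv=0\}$. Finally put
$$
 \delta=c_3-1-c_2(c_2-1).
$$
\end{notation}

By \cite{Cu1,Eg} the irreducible modules with endpoint $0$ or $1$ are thin as
well. So by \eqref{inj}, $U$ is spanned by the spaces $\Es_2W$ with $W$
irreducible of endpoint $2$. Its orthogonal complement in $\Es_2V$ is
$R\Es_1V$.

For $p\in\G(x)$ we call $\ell_p=\G(p)\setminus\{x\}$ a {\em line} of $\Sigma$.
A line has $k-1$ vertices, two lines have $c_2-1$ common vertices, and each
$u\in\Sigma$ is on $c_2$ lines. If $u\notin\ell_p$ then
$|u^\perp\cap\ell_p|=c_3-1$. Hence for $g\in\Es_1V$ and $f\in\Es_2V$,
\begin{equation}\label{LR}
 LRg=b_2\,g+(c_2-1)\Big(\sum g\Big)\one_1,\qquad
 LHf=b_3\,Lf+(c_3-1)\Big(\sum f\Big)\one_1 .
\end{equation}
In particular the eigenvalues of $H$ on $R\Es_1V$ are $|u^\perp|$ (once) and
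$b_3$ ($k-1$ times).

For $z\in\G_i(x)$ with $2\le i\le D-2$ we define
$$
 S_z=\G(x)\cap\G_{i-1}(z),\quad C_z=\Sigma\cap\G_{i-2}(z),\quad
 B_z=\Sigma\cap\G_{i+2}(z),\quad N_z=\Sigma\setminus B_z ,
$$
and $\alpha_z(u)=|S_z\cap\G(u)|$ for $u\in\Sigma$. Then
$C_z^\perp\subseteq N_z$ and
\begin{equation}\label{sizes}
 |C_z|=\frac{c_ic_{i-1}}{c_2},\qquad
 |N_z|=\frac{k(c_i+c_{i+1}-1)-c_ic_{i+1}}{c_2}.
\end{equation}
For $i=2$ we have $N_z=z^\perp$, so \eqref{sizes} also gives $|u^\perp|$.

\begin{lemma}\label{curtin}
{\rm (\cite[Sections 10, 11]{Cu2}; see \cite[Lemmas 3.5, 6.1]{MM})}
With reference to Notation \ref{N1}, let $W$ be an irreducible $T$-module with
endpoint $2$. Let $0\ne v\in\Es_2W$ and $Hv=\tau v$. Then $\tau$ determines $W$
up to isomorphism. For $2\le i\le D-2$ there is a unique scalar $\varphi_i$
such that $\Es_iA_{i+2}v=\varphi_i\Es_iA_{i-2}v$. These scalars satisfy
$$
 \varphi_2=-\tau,\quad \omega_2=b_2+c_2\tau,\quad
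 \varphi_i=\frac{b_{i+1}\varphi_{i-1}}{\omega_{i-1}},\quad
 \omega_i=c_{i-2}\varphi_{i-1}+b_i-c_i\varphi_i\quad(i\ge3),
$$
where $\omega_2,\ldots,\omega_{D-3}$ are positive.
\end{lemma}

\section{The growth of the intersection numbers}

In this section we show that each $c_j$ is small compared with $k$ when $D$ is
large. Thinness is not used. Related second moment arguments appear in
\cite[Theorem 12]{Cu0} and \cite{Ch}.

\begin{lemma}\label{growth}
With reference to Notation \ref{N1}, let $i,j\ge1$ and $i+j\le D$. Then
$$
 \Big(1-\frac{c_{i+j}}{k}\Big)^j\le\Big(1+\frac{c_ic_j}{k}\Big)^{-1}.
$$
\end{lemma}
\proof
Fix $x,y$ at distance $j$ and choose $z\in\G_i(x)$ uniformly at random. The
probability that $\partial(y,z)=i+j$ is
$b_i\cdots b_{i+j-1}/(b_0\cdots b_{j-1})$, which is at least the left side.

Let $\nu=|\G(x)\cap\G_{j-1}(y)\cap\G_{i-1}(z)|$. If $\partial(y,z)=i+j$ then
$\nu=0$. The sets $\G(x)\cap\G_{i-1}(z)$ form a $2$-design on $\G(x)$. Indeed,
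each point is in $p^1_{i,i-1}$ of them, and $p^2_{i-1,i+1}$ of these omit a
given second point. So $\nu$ has mean $\lambda=c_ic_j/k$, and $\nu(\nu-1)$ has
mean
$$
 \frac{c_i(c_i-1)c_j(c_j-1)}{k(k-1)}\le\lambda^2 .
$$
By the Cauchy--Schwarz inequality, $\nu=0$ with probability at most
$1/(1+\lambda)$. \qed

\begin{notation}\label{N2}
Consider an infinite sequence of graphs $\G$ as in Notation \ref{N1}, whose
diameters tend to infinity. Assertions about $\G$ refer to all but finitely
many members of the sequence. An index is {\em fixed} if it is constant along
the sequence. We write $\Os(k^a)$ for a quantity of absolute value at most
$k^{a+o(1)}$, uniformly in the vertices and sets of vertices involved.
\end{notation}

There are only finitely many distance-regular graphs of each valency $k\ge3$
\cite{BDKM}. So $k\to\infty$ along the sequence.

\begin{corollary}\label{small}
With reference to Notation \ref{N2}, $c_j=\Os(1)$ for each fixed $j$.
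\end{corollary}
\proof
Otherwise there is $\eta>0$ such that $c_j\ge2jk^\eta$ along a subsequence. By
Lemma \ref{growth} and Bernoulli's inequality,
$$
 c_{i+j}\ge\frac{\min\{c_ic_j,k\}}{2j}\ge
 \min\Big\{c_ik^\eta,\frac{k}{2j}\Big\}.
$$
Hence $c_i\ge k/(2j)$ for some fixed $i$. Since $c_{i+j}\le k/2$, Lemma
\ref{growth} now gives $c_j\le 2j\,2^j$, a contradiction. \qed

\medskip\noindent
In particular $|C_z|=\Os(1)$ and $|N_z|=\Os(k)$ for fixed $i$. Moreover, two
nonadjacent vertices of $\Delta$ have at most $p^4_{22}=\Os(1)$ common
neighbours in $\Delta$.

\section{Thinness implies a counting identity}

In this section we derive the identity on which the next two sections rest.

\begin{definition}
With reference to Notation \ref{N1}, for $3\le i\le D-2$ and $u,w\in\Sigma$ put
$$
 M_i(u,w)=\frac{|\{z\in\G_i(x)\mid u,w\in C_z\}|}{p^2_{i,i-2}}.
$$
\end{definition}

Thus $M_i(u,w)$ is the probability that $w\in C_z$, given that $u\in C_z$. We
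have $M_i(u,u)=1$, and each row of $M_i$ has sum $|C_z|$.

\begin{lemma}\label{Mbound}
With reference to Notation \ref{N2}, fix $i\ge3$. If $u\sim w$ then
$M_i(u,w)\le 3c_{i-1}/k$. If $\partial(u,w)=4$ then $M_i(u,w)=\Os(k^{-2})$.
\end{lemma}
\proof
Put $j=i-2$ and $h=\partial(u,w)$. The numerator of $M_i(u,w)$ is at most
$p^h_{jj}=k_jp^j_{hj}/k_h$. The denominator is
$k_jb_jb_{j+1}/(kb_1)=k_j(1+o(1))$. For $h=2$ we have
$$
 \frac{p^j_{2j}}{k_2}\le 1-\frac{b_jb_{j+1}}{kb_1}\le\frac{c_j+c_{j+1}}{k}.
$$
For $h=4$, counting walks with two steps up and two steps down gives
$p^j_{4j}\le6k^2c_{j+2}^2$, while $k_4=k^{4-o(1)}$. \qed

\begin{theorem}\label{identity}
With reference to Notation \ref{N2}, fix $i\ge3$. For $z\in\G_i(x)$ and
$u\in\Sigma$,
\begin{equation}\label{star}
 |C_z\cap u^\perp|=\chi_{N_z}(u)+\sum_{w\in N_z,\;w\sim u}M_i(u,w)+\Os(k^{-1}).
\end{equation}
Moreover $N_z=C_z^\perp$.
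\end{theorem}
\proof
Put $P=\Es_iA_{i-2}\Es_2$ and $Q=\Es_iA_{i+2}\Es_2$. We claim that
\begin{equation}\label{PQ}
 Q^tPP^t=P^tPQ^t .
\end{equation}
Both sides vanish on an irreducible module $W$ unless $\Es_2W$ and $\Es_iW$ are
nonzero. In that case both spaces have dimension one. With respect to unit
vectors in them, $P$ and $Q$ act as scalars $a$ and $b$, and both sides act as
$\overline b\,|a|^2$. This proves \eqref{PQ}.

Now $P^tP=p^2_{i,i-2}M_i$. Also $Q^tP=p^4_{i-2,i+2}\Es_2A_4\Es_2$ by the
triangle inequality. So the $(u,z)$-entry of \eqref{PQ} reads
$$
 \frac{b_ib_{i+1}}{b_2b_3}\,|C_z\setminus u^\perp|=\sum_{w\in B_z}M_i(u,w).
$$
The fraction is $1+\Os(k^{-1})$. Subtract both sides from $|C_z|$ to get
$$
 |C_z\cap u^\perp|=\sum_{w\in N_z}M_i(u,w)+\Os(k^{-1}).
$$
By Lemma \ref{Mbound} the terms with $\partial(u,w)=4$ contribute
$\Os(k^{-1})$ in total, and \eqref{star} follows. If $u\in N_z$, the right side
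of \eqref{star} is positive, so $u\in C_z^\perp$. \qed

\medskip\noindent
We will separate the vertices on a line with $u$ from the other vertices of
$u^\perp$. Let $Y(u)$ be the set of $w\in\Sigma$ such that $w\sim u$ and no line
contains both $u$ and $w$. The $c_2$ lines on $u$ cover $c_2k+\Os(1)$ vertices.
So by \eqref{sizes},
\begin{equation}\label{Ysize}
 |Y(u)|=\frac{\delta k}{c_2}+\Os(1).
\end{equation}
In particular the integer $\delta$ is nonnegative. The parameter $\Delta_2$ of
\cite{MM} is also equal to $\delta k/c_2+\Os(1)$.

\section{The case of a large clique}

A maximal clique $K$ of $\Delta$ is called {\em large} if $|K|\ge k^{1/2}$ and
$K$ is not of the form $\G(w)$. In this section we show that $\G$ is a doubled
Odd or doubled Grassmann graph whenever $\Delta$ has a large clique.

Let $K$ be a large clique. We make two observations. First, a vertex outside
$K$ is nonadjacent in $\Delta$ to some vertex of $K$, so it has $\Os(1)$
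neighbours in $K$ in the graph $\Delta$. Second, if $\G(w)$ meets $K$, then some
$y\in K$ is at distance $3$ from $w$, so $|\G(w)\cap K|\le c_3$.

\begin{lemma}\label{constant}
With reference to Notation \ref{N2}, fix $i\ge3$. Let $K$ be a large clique and
$x\in K$. Then $|K\cap\G_{i-2}(z)|$ takes at most one nonzero value as $z$
ranges over $\G_i(x)$.
\end{lemma}
\proof
Put $\ell=K\setminus\{x\}$, so that $K\cap\G_{i-2}(z)=C_z\cap\ell$. Assume this
set is nonempty. Then $\ell\subseteq N_z$. We sum \eqref{star} over
$u\in\ell$. By the first observation, the vertices of $C_z\setminus\ell$
contribute $\Os(1)$ to the left side. By the same observation and Lemma
\ref{Mbound}, the $\Os(k)$ vertices $w\in N_z\setminus\ell$ contribute $\Os(1)$
to the right side. Dividing by $|\ell|$, we obtain
$$
 |C_z\cap\ell|=\frac1{|\ell|}\sum_{u,w\in\ell}M_i(u,w)+\Os(k^{-1/2}).
$$
The main term does not depend on $z$, and the left side is an integer. \qed

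\begin{lemma}\label{cliquepar}
With reference to Notation \ref{N2}, assume $\Delta$ has a large clique. Then
$c_2=1$ and $c_3=c_4\ge2$.
\end{lemma}
\proof
Let $K$ be a large clique. Suppose $\G(w)$ and $\G(w')$ both meet $K$. By the
second observation some vertex of $K$ is at distance $3$ from both $w$ and
$w'$. So by Lemma \ref{constant} there is an integer $s$ such that each $\G(w)$
meets $K$ in $0$ or $s+1$ vertices. Here $1\le s\le c_3-1$. Fix $x\in K$ and put
$\ell=K\setminus\{x\}$. Counting paths of length $2$ from $x$ to $\ell$ gives
$$
 |\ell|=sk/c_2 .
$$

Let $z\in\G_3(x)$. If $C_z$ meets $\ell$, then $|C_z\cap\ell|=s+1$ and
$\ell\subseteq N_z$. Suppose $C_z$ does not meet $\ell$. Since
$N_z=C_z^\perp$, the set $\ell\cap N_z$ has $\Os(1)$ elements. These vertices
and $x$ make up $K\cap\G_3(z)$, and the rest of $K$ lies in $\G_5(z)$. Any two
such vertices $z$ are therefore at distance $5$ from a common vertex of $K$. By
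Lemma \ref{constant} with $i=5$, the number $n=|\ell\cap N_z|$ is the same for
all of them.

We compute $n$ by averaging over $z\in\G_3(x)$. Put $\xi=1+sc_3/(s+1)$. A given
$u\in\Sigma$ lies in $C_z$ with probability $c_3/k_2$, and in $N_z$ with
probability $|N_z|/k_2$. So $C_z$ meets $\ell$ with probability
$(\xi-1)/(k-1)$, and
$$
 \frac{|\ell|\,|N_z|}{k_2}=\frac{\xi-1}{k-1}\,|\ell|+\frac{k-\xi}{k-1}\,n .
$$
Using \eqref{sizes} we find
$$
 \frac{c_2n}{s}=c_3+c_4-\xi-\frac{(\xi-c_3)(\xi-c_4)}{k-\xi}.
$$
After multiplication by $s(s+1)$, all terms but the last are integers and the
last is $\Os(k^{-1})$. So the last term is zero. Since $\xi\le c_3\le c_4$, this
forces $\xi=c_3$, that is, $s=c_3-1$.

For $u\in\ell$, the set $Y(u)$ contains all but $\Os(1)$ vertices of $\ell$. So
$\delta\ge s=c_3-1$ by \eqref{Ysize}. Hence $c_2=1$ and $\delta=s$. It follows
that $\ell$ and the line on $u$ cover all but $\Os(1)$ vertices of $u^\perp$.

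Finally choose $z\in\G_3(x)$ such that $C_z$ meets $\ell$. As $|C_z|=c_3=s+1$, we
have $C_z\subseteq\ell$. Therefore
$|N_z|=|C_z^\perp|\le sk+c_3k+\Os(1)$. Comparing with \eqref{sizes} gives
$c_4\le s+1=c_3$. \qed

\begin{theorem}\label{doubled}
With reference to Notation \ref{N2}, assume $\Delta$ has a large clique. Then
$\G$ is a doubled Odd graph or a doubled Grassmann graph.
\end{theorem}
\proof
By Lemma \ref{cliquepar} we have $c_2=1$ and $c_3=c_4=q+1$ with $q\ge1$.

Assume $q\ge2$. A theorem of Ray-Chaudhuri and Sprague \cite{RS},
\cite[Theorem 9.3.9]{BCN} concerns a finite connected partial linear space with
the following properties. Each line has at least $q^2+q+1$ points, and each
point is on more than $q+1$ lines. In the incidence graph, if a line or a point
is at distance $3$ or $4$ from a point $y$, then exactly $q+1$ lines on $y$ are
closer to it. The conclusion is that the points and lines are the
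$e$-dimensional and $(e+1)$-dimensional subspaces of a vector space over
$GF(q)$. The hypotheses hold for the two halves of $\G$. As $\G$ is regular, the
vector space has dimension $2e+1$, and $\G$ is a doubled Grassmann graph.

Assume $q=1$. The $k$ lines partition $\Sigma$, and each $u\in\Sigma$ has one
neighbour on each line not containing it. We claim that $Y(u)$ is a clique.
Suppose $y,y'\in Y(u)$ are nonadjacent. They have $p^4_{22}=4$ common neighbours
in $\Delta$, namely $x$, $u$, and one vertex on each of the lines on $y$ and
$y'$. The last three are at distance $2$ from $x$. The set $\G(y)\cap\G_3(y')$
has two vertices, each adjacent in $\G$ to two of these four. The one that is
not adjacent to $x$ has three neighbours in $\G_2(x)$, counting $y$. This
contradicts $c_3=2$, and the claim follows.

So a halved graph of $\G$ is locally the $k\times(k-1)$ grid, and two of its
vertices at distance $2$ have four common neighbours. By
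\cite[Theorem 9.1.3]{BCN}, a connected locally grid graph with the latter
property is a Johnson graph or a quotient of some $J(2m,m)$. The grid is not
square, so the halved graph is $J(2k-1,k-1)$. The sets $\G(w)$ in it are its
maximal cliques of size $k$. Hence $\G$ is a doubled Odd graph. \qed

\section{The case of no large clique}

In this section we assume the following notation. Our goal is to show that
$\delta=0$.

\begin{notation}\label{N3}
With reference to Notation \ref{N2}, assume $\Delta$ has no large clique. For
$u,y\in\Sigma$ put $\lambda(u,y)=|Y(u)\cap y^\perp|$. Say that $u$ is
{\em close} to $y$ if $\lambda(u,y)\ge k^{3/4}$. For $z\in\G_i(x)$ define an
integer-valued function on $\Sigma$ by
$$
 \varrho_z(u)=|C_z\cap u^\perp|-\chi_{N_z}(u)-(c_{i-1}-1)\alpha_z(u).
$$
\end{notation}

\begin{lemma}\label{close}
With reference to Notation \ref{N3}, the number of vertices close to a given
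$y\in\Sigma$ is $\Os(k^{1/2})$.
\end{lemma}
\proof
Let $u$ be close to $y$. Put $Z=Y(u)\cap y^\perp$, $n=|Z|$ and $\mu=p^4_{22}$. We
claim that at least half of the pairs in $Z$ are nonadjacent in $\Delta$.

Suppose not. Then at least $n/4$ vertices have at least $n/4$ neighbours in
$Z$. There are at most $\mu n^2/2$ induced paths of length $2$ in $Z$. So one of
these vertices has at most $2\mu n$ nonadjacent pairs among its neighbours. By
Tur\'an's theorem, $Z$ contains a clique $Z'$ with at least
$n/(64\mu+4)\ge k^{1/2}$ vertices. A maximal clique containing
$Z'\cup\{x,u\}$ is not large, so it equals some $\G(p)$. Then $Z'$ and $u$ lie
on the line $\ell_p$, contrary to $Z'\subseteq Y(u)$. This proves the claim.

The set $y^\perp$ contains $\Os(k^2)$ nonadjacent pairs. Each lies in $u^\perp$
for at most $\mu$ vertices $u$. By the claim, each $u$ close to $y$ accounts
for at least $k^{3/2}/5$ of them. The result follows. \qed

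\begin{lemma}\label{rho}
With reference to Notation \ref{N3}, fix $i\ge3$ and let $z\in\G_i(x)$. Then
the following {\rm (i)--(iii)} hold.
\begin{itemize}
\item[{\rm (i)}]
$\displaystyle\varrho_z(u)=\sum_{w\in Y(u)\cap C_z^\perp}M_i(u,w)+\Os(k^{-1})$
for $u\in\Sigma$. In particular $\varrho_z\ge0$.
\item[{\rm (ii)}]
$\displaystyle\varrho_z(u)\le\frac{6c_{i-1}}{k}\sum_y\lambda(u,y)$, where the sum
is over the $y\in C_z$ to which $u$ is close.
\item[{\rm (iii)}] We have
\begin{eqnarray}
 c_{i+1}&=&1+(c_2-1)c_i+\frac{\delta c_ic_{i-1}}{c_2},\label{rec}\\
 c_2\sum\varrho_z&=&c_i\big(c_{i+1}-c_2-(c_3-c_2)c_{i-1}\big).\label{mass}
\end{eqnarray}
\end{itemize}
\end{lemma}
\proof
(i) Let $\ell_p$ be a line on $u$. Whenever $u\in C_{z'}$ we have
$|C_{z'}\cap\ell_p|=c_{i-1}$. So the sum of $M_i(u,w)$ over
$w\in\ell_p\setminus\{u\}$ is $c_{i-1}-1$. If $p\in S_z$ then
$\ell_p\subseteq N_z$. Otherwise $|\ell_p\cap N_z|=c_{i+1}-1=\Os(1)$. Two lines
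have $\Os(1)$ common vertices. So by Lemma \ref{Mbound}, the lines on $u$
contribute $(c_{i-1}-1)\alpha_z(u)+\Os(k^{-1})$ to the sum in \eqref{star}. Now
apply Theorem \ref{identity}.

\smallskip\noindent
(ii) By (i) and Lemma \ref{Mbound},
$$
 \varrho_z(u)\le\frac{3c_{i-1}}{k}\sum_{y\in C_z}\lambda(u,y)+\Os(k^{-1}).
$$
The vertices $y$ to which $u$ is not close contribute $\Os(k^{-1/4})$. An
integer that is at most $a+1/2$, where $a\ge0$, is at most $2a$.

\smallskip\noindent
(iii) We have $\sum_u|C_z\cap u^\perp|=|C_z|\,|u^\perp|$ and
$\sum\alpha_z=c_i(k-1)$. So by \eqref{sizes},
$$
 c_2\sum\varrho_z
 =k\Big(1+(c_2-1)c_i+\frac{\delta c_ic_{i-1}}{c_2}-c_{i+1}\Big)
 +c_i\big(c_{i+1}-c_2-(c_3-c_2)c_{i-1}\big).
$$
By (ii) and Lemma \ref{close}, the left side is $\Os(k^{1/2})$. The coefficient
of $k$ is an integer divided by $c_2$, and the last term is $\Os(1)$. So the
coefficient of $k$ is zero. \qed

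\begin{theorem}\label{delta0}
With reference to Notation \ref{N3}, put $q=c_2-1$. Then $c_3=[3]$ and
$c_4=[4]$. Moreover, for all $x\in X$, $z\in\G_3(x)$ and $u\in\G_2(x)$,
\begin{equation}\label{exact}
 |C_z\cap u^\perp|=\chi_{N_z}(u)+q\,\alpha_z(u).
\end{equation}
\end{theorem}
\proof
Suppose $\delta\ge1$. Let $y\in\Sigma$ and pick $z\in\G_3(x)\cap\G(y)$. For
$w\in Y(u)$ we have $M_3(u,w)=c_2/b_2$. So Lemma \ref{rho}(i) gives
$\lambda(u,y)/k\le\varrho_z(u)+\Os(k^{-1})$. Sum this over the vertices $u$
close to $y$. By Lemma \ref{close}, \eqref{mass} and $\varrho_z\ge0$,
$$
 \frac1k\sum_{u\hbox{\scriptsize\ close to }y}\lambda(u,y)
 \le c_3c_4+o(1)\le 2c_4^2 .
$$

Now take $z\in\G_{12}(x)$. By Lemma \ref{rho}(ii) and the last inequality,
$\sum\varrho_z\le12\,c_4^2c_{11}|C_z|$. By \eqref{sizes} and \eqref{mass} this
gives
\begin{equation}\label{upper}
 c_{13}\le 13\,c_4^2c_{11}^2 .
\end{equation}
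Put $e_j=c_j/c_2$. By \eqref{rec} we have $e_{j+1}\ge e_je_{j-1}$ for
$3\le j\le12$. Hence
$$
 e_{13}\ge e_{11}^2e_{10},\qquad e_{10}\ge e_4^{13}.
$$
From $\delta\ge1$ we get $e_4\ge e_3\ge c_2-1+2/c_2$. So $e_4\ge2$ and
$c_2\le e_4+1\le e_4^2$. Now \eqref{upper} yields
$e_{10}\le13\,e_4^2c_2^3<e_4^{12}$, a contradiction.

Therefore $\delta=0$, that is, $c_3=[3]$. Then $c_4=[4]$ by \eqref{rec}. By
\eqref{Ysize} we have $|Y(u)|=\Os(1)$. So $\varrho_z=0$ by Lemma \ref{rho}(i),
and for $i=3$ this is \eqref{exact}. \qed

\section{The intersection numbers when $\delta=0$}

So far we have used only the subconstituents near the base vertex. We now
determine all the $c_i$ except the last. Throughout this section and the next,
$q=c_2-1$.

\begin{lemma}\label{spectrum}
With reference to Notation \ref{N3}, each eigenvalue of $H$ on $U$ is $0$ or
$-q^2$. If $q\ge1$ then $-q^2$ occurs.
\end{lemma}
\proof
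Let $v$ and $\tau$ be as in Lemma \ref{curtin}. Equation \eqref{exact} says that
$$
 \chi_{B_z}=\one_2-H\chi_{C_z}+qR\chi_{S_z}\qquad(z\in\G_3(x)).
$$
Taking the inner product with $v$ gives $\varphi_3=-\tau$. On the other hand
$\varphi_3=-\tau b_4/(b_2+c_2\tau)$. So $\tau=0$ or
$\tau=(c_2-c_4)/c_2=-q^2$.

The trace of $H$ is $k_2$. So its trace on $U$ is less than
$k_2-(k-1)b_3=(k-1)(k/c_2-b_3)$. This is negative if $c_2\ge2$. \qed

\begin{theorem}\label{allci}
With reference to Notation \ref{N3}, we have $c_i=[i]$ for $1\le i\le D-1$.
\end{theorem}
\proof
Let $4\le i\le D-2$ and assume $c_j=[j]$ for $j\le i$. We apply Lemma
\ref{curtin}. If $\tau=0$ then $\varphi_i=0$. If $\tau=-q^2$ then, by induction
on $j$, we have $\varphi_j=q^2$ and $\omega_j=k-[j+2]$ for $2\le j\le i-1$. By
Lemma \ref{spectrum} it follows that $k-[i+1]>0$. It also follows that every
irreducible module with endpoint $2$ has
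$$
 \varphi_i=-t\tau,\qquad\hbox{where } t=\frac{b_{i+1}}{k-[i+1]}.
$$

Let $z\in\G_i(x)$. By the above, $\chi_{B_z}+tH\chi_{C_z}$ is orthogonal to $U$.
So it equals $Rg$ for some $g\in\Es_1V$. We have
$L\chi_{C_z}=c_{i-1}\chi_{S_z}$ and
$L\chi_{B_z}=b_{i+1}(\one_1-\chi_{S_z})$. So by \eqref{LR}, $g$ is a linear
combination of $\one_1$ and $\chi_{S_z}$. Evaluating at a vertex of $B_z$, we
find that for some scalar $a$,
$$
 \chi_{B_z}+tH\chi_{C_z}=\one_2+a\,\alpha_z .
$$
Sum this equation over a line $\ell_p$, first with $p\in S_z$ and then with
$p\notin S_z$. We obtain
\begin{eqnarray*}
 t\,c_{i-1}(k-1+qc_i-q^2-q)-a\,(k-1+qc_i-q)&=&k-1,\\
 t\,(k-[i+1]+qc_ic_{i-1})-a\,qc_i&=&k-1 .
\end{eqnarray*}
Since $c_i=qc_{i-1}+1$ and $[i+1]=qc_i+1$, one solution is
$(t,a)=(1,c_{i-1}-1)$. If there were another, the two left sides would be
proportional, and hence equal. This would give $k-1=q$, which is false. So
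$t=1$, that is, $c_{i+1}=[i+1]$. \qed

\begin{corollary}\label{q01}
With reference to Notation \ref{N3}, we have $q\ge1$. If $q=1$ then $\G$ is the
$D$-cube or the folded $2D$-cube.
\end{corollary}
\proof
If $q=0$ then $c_{D-1}=1$, and $\G$ is the incidence graph of a generalized
$D$-gon of order $(k-1,k-1)$. Then $D\le6$ by the Feit--Higman theorem
\cite[Theorem 6.5.1]{BCN}, a contradiction.

Assume $q=1$. A bipartite distance-regular graph with $c_2=2$ and $c_3=3$ is
covered by the $k$-cube \cite[Proposition 4.3.6]{BCN}. Since
$k_i={k\choose i}$ for $i\le D-1$, the covering map is injective on balls of
radius $D-1$. So each fibre is a binary code with even distances, minimum
distance at least $2D$ and covering radius $D$. Deleting a coordinate gives a
perfect $(D-1)$-error-correcting code of length $k-1$. A perfect binary code
correcting four or more errors has one word or two complementary words
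\cite{Ti}. So either the fibres are single vertices, or $k=2D$ and they are
antipodal pairs. \qed

\section{A covering graph}

For $q\ge2$ it remains to show that $k=[D]$. We will show that $\G$ is covered
by a graph in which the formula $c_i=[i]$ holds all the way out.

\begin{notation}\label{N4}
With reference to Notation \ref{N3}, assume $q\ge2$. Put
$\theta=(k-q-1)/q$ and $\kappa=(q+1)/q$. For $w\in X$ let $\psi_w$ be the
function $y\mapsto q^{-\partial(w,y)}$. For $y,z$ at distance $3$ and a function
$f$ put
$$
 \Lambda_{yz}(f)=q\big(f(z)-f(y)\big)
 -\sum_{w\in\G_2(y)\cap\G(z)}f(w)+\sum_{w\in\G(y)\cap\G_2(z)}f(w).
$$
\end{notation}

Note that $\Lambda_{zy}=-\Lambda_{yz}$ and that $\Lambda_{yz}$ vanishes on
constants. For scalars $c$ and integers $i\ge0$ we have
\begin{equation}\label{ceq}
 c\,q^{1-i}+(k-c)q^{-1-i}=\theta q^{-i}+\kappa
 \quad\Longleftrightarrow\quad c=[i].
\end{equation}
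So by Theorem \ref{allci},
\begin{equation}\label{eig}
 A\psi_w=\theta\psi_w+\kappa\qquad\hbox{on }\G_{\le D-1}(w).
\end{equation}

\begin{lemma}\label{bal2}
With reference to Notation \ref{N4}, we have $\Lambda_{yz}(\psi_x)=0$ whenever
$\partial(x,y)\le2$.
\end{lemma}
\proof
Suppose $\partial(x,y)$ and $\partial(x,z)$ differ by $3$. Then
$\Lambda_{yz}(\psi_x)$ is a multiple of
\begin{equation}\label{geod}
 q(q^{-3}-1)-[3]q^{-2}+[3]q^{-1}=0 .
\end{equation}
Otherwise, after interchanging $y$ and $z$ if necessary, we have
$\partial(x,y)=i$ and $\partial(x,z)=i+1$ with $i\in\{1,2\}$. Put
$$
 \gamma=|\G(y)\cap\G_2(z)\cap\G_{i-1}(x)|,\qquad
 \gamma'=|\G_2(y)\cap\G(z)\cap\G_i(x)| .
$$
Then $q^{i+2}\Lambda_{yz}(\psi_x)=(q^2-1)(1+q\gamma-\gamma')$. For $i=1$ we have
$\gamma=1$ and $\gamma'=q+1$. For $i=2$ we have $\gamma'=1+q\gamma$, by
\eqref{exact} with $u=y$. \qed

\begin{lemma}\label{bal}
With reference to Notation \ref{N4}, we have $\Lambda_{yz}(\psi_x)=0$ whenever
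$\partial(x,y)\le D-3$.
\end{lemma}
\proof
In this proof $y$ is the base vertex, so $\Es_j,\one_j,L,R$ refer to $y$. Put
$f_j=\Es_j\psi_x$ and $t=\psi_x(y)$. Let $r\in\Es_3V$ be the function
$z\mapsto\Lambda_{yz}(\psi_x)$. Then
$$
 r=qf_3-Rg,\qquad\hbox{where } g=f_2-\frac1{c_2}Rf_1+\frac{qt}{c_3}\one_2 .
$$
By \eqref{eig},
\begin{equation}\label{Lf}
 Lf_3=\theta f_2+\kappa\one_2-Rf_1,\qquad
 Lf_2=\theta f_1+(\kappa-t)\one_1 .
\end{equation}
We will show that $Lr=0$ and $\la r,f_3\ra=0$. These give
$\Vert r\Vert^2=q\la r,f_3\ra-\la Lr,g\ra=0$, as required.

Fix $u\in\G_2(y)$. By \eqref{Lf} we have $(Lr)(u)=h(x)$, where $h$ does not
depend on $x$ and is a linear combination of a constant function and the
$\psi_w$ with $w\in\G_{\le2}(y)$. The function $h$ lies in the sum of the
irreducible $T(y)$-modules with endpoint at most $2$. By Lemma \ref{bal2} it
vanishes on $\G_{\le2}(y)$. By \eqref{eig}, $Ah-\theta h$ is constant on
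$\G_{\le D-3}(y)$, and evaluating at $y$ shows that the constant is zero. So
$$
 L\Es_{j+1}h=\theta\Es_jh-R\Es_{j-1}h\qquad(2\le j\le D-3).
$$
By \eqref{inj} and induction, $h$ vanishes on $\G_{\le D-2}(y)$. Hence $Lr=0$.

Next, $[i]$ is an affine function of $q^i$. So on $\G_{\le D-1}(x)$, the matrix
$A$ sends a polynomial in $\psi_x$ of degree at most $m$ to another such
polynomial. Therefore, for $j\le3$, the numbers $\sum f_j=(A_j\psi_x)(y)$ and
$\Vert f_j\Vert^2=(A_j\psi_x^2)(y)$ are polynomials in $t$ of degree at most $1$
and $2$, respectively. Their coefficients depend only on $q$ and $k$. By
\eqref{LR} and \eqref{Lf}, the numbers $\Vert Rf_1\Vert^2$ and
$\la f_2,Rf_1\ra=\la Lf_2,f_1\ra$ are such polynomials of degree at most $2$.
Hence so is
$$
 \la r,f_3\ra=q\Vert f_3\Vert^2-\la g,\;\theta f_2+\kappa\one_2-Rf_1\ra .
$$
By Lemma \ref{bal2} this polynomial vanishes at $t=1,q^{-1},q^{-2}$. So it is
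zero. \qed

\begin{lemma}\label{cover}
With reference to Notation \ref{N4}, we have $k=[d]$ for some integer $d$.
Moreover, every eigenvalue of $\G$ has the form $[d-j]-[j]$ with $0\le j\le d$.
\end{lemma}
\proof
By an {\em affine combination} we mean a linear combination whose coefficients
sum to $1$. For $y\in X$, let ${\cal A}_y$ be the set of restrictions to
$\G_{\le2}(y)$ of the affine combinations of the $\psi_w$ with
$w\in\G_{\le2}(y)$. Let $f$ be an affine combination of the $\psi_w$ with
$w\in\G_{\le6}(y)$. We claim:
\begin{itemize}
\item[(a)] the restriction of $f$ to $\G_{\le2}(y)$ lies in ${\cal A}_y$;
\item[(b)] this restriction determines $f$ on $\G_{\le3}(y)$.
\end{itemize}
Claim (b) holds because $\Lambda_{yz}(f)=0$ for all $z\in\G_3(y)$, by Lemma
\ref{bal}. For (a), let $3\le\partial(y,w)\le6$, and choose $y'$ on a geodesic
from $y$ to $w$ with $\partial(y',w)=3$. We have $\Lambda_{y'w}(\psi_x)=0$ for
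all $x\in\G_{\le2}(y)$, and $\psi_x(w')=\psi_{w'}(x)$ for all $w'$. So on
$\G_{\le2}(y)$, the function $\psi_w$ is an affine combination of functions
$\psi_{w'}$ with $w'$ closer to $y$. Claim (a) follows by induction.

Define a graph on the pairs $(y,g)$ with $y\in X$ and $g\in{\cal A}_y$, as
follows. Write $(y,f)$ for the pair formed by $y$ and the restriction of $f$.
For each edge $yu$ of $\G$, join $(y,f)$ to $(u,f)$ whenever $f$ is an affine
combination of the $\psi_w$ with $w\in\G_{\le6}(y)\cap\G_{\le6}(u)$. By (a) and
(b), each pair $(y,g)$ has exactly one neighbour above each $u\in\G(y)$. Fix
$x\in X$, and let $\tilde\G$ be the component containing
$\tilde x=(x,\psi_x)$. Then $\tilde\G$ is a connected cover of $\G$, and so it
is bipartite.

Define $F$ on $\tilde\G$ by $F(y,g)=g(y)$. Given a vertex $(y,g)$, let $g$ be the
restriction of an affine combination $f$ of the $\psi_w$ with
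$w\in\G_{\le2}(y)$. The map $u\mapsto(u,f)$ is an isomorphism from
$\G_{\le3}(y)$ onto the ball of radius $3$ about $(y,g)$, and it identifies $f$
with $F$. Hence the equations
$$
 AF=\theta F+\kappa,\qquad \Lambda_{\tilde y\tilde z}(F)=0
$$
hold throughout $\tilde\G$. Each of the two sums in
$\Lambda_{\tilde y\tilde z}$ has $[3]$ terms.

We claim that $F=q^{-i}$ at distance $i$ from $\tilde x$. This is clear for
$i\le2$. Let $\tilde z$ be at distance $i\ge3$, and choose $\tilde y$ at distance
$i-3$ on a geodesic from $\tilde x$ to $\tilde z$. The vertices in the two sums
of $\Lambda_{\tilde y\tilde z}$ are at distance $i-1$ and $i-2$ from $\tilde x$,
respectively. So the claim follows from \eqref{geod} and induction.

By \eqref{ceq}, each vertex at distance $i$ from $\tilde x$ now has exactly $[i]$
neighbours at distance $i-1$. Since $[i]\le k$, there is a largest such
distance $d$, and $k=[d]$.

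Finally, let $\zeta$ be an eigenvalue of $\G$, and choose an eigenvector that is
nonzero at $x$. Lift it to $\tilde\G$ and average it over the spheres about
$\tilde x$. We obtain an eigenvector, with eigenvalue $\zeta$, of the
intersection matrix given by $c_i=[i]$ and $b_i=[d]-[i]$ $(0\le i\le d)$. This
matrix is triangular in the basis of functions $i\mapsto q^{-ij}$
$(0\le j\le d)$, with diagonal entries $[d-j]-[j]$. \qed

\medskip\noindent
The last step is a divisibility argument, in the spirit of the nonexistence
proofs for perfect codes in \cite{Chi}.

\begin{theorem}\label{lastc}
With reference to Notation \ref{N4}, we have $c_i=[i]$ for $1\le i\le D$.
\end{theorem}
\proof
By Theorem \ref{allci} it suffices to show that $k=[D]$. The spectrum of $\G$ is
symmetric about $0$. So the trace of the square of the intersection matrix
gives
$$
 \sum_{0<\zeta<k}\zeta^2=\sum_{i=0}^{D-1}b_ic_{i+1}-k^2
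 =\sum_{i=1}^{D-2}c_ib_{i+1}
 =\sum_{i=1}^{D-2}[i]\,q^{i+1}[d-i-1],
$$
where $\zeta$ ranges over distinct eigenvalues of $\G$. The right side is
congruent to $q^2$ modulo $q^3$. By Lemma \ref{cover}, each $\zeta$ equals
$q^j[d-2j]$ for some $j\ge1$. So $j=1$ occurs, that is, $q[d-2]=\theta$ is an
eigenvalue of $\G$.

By \eqref{ceq}, the sequence $q^{-i}+\kappa/(\theta-k)$ $(0\le i\le D)$ satisfies
the eigenvector equations of the intersection matrix for $\theta$ in rows
$0,\ldots,D-1$. These equations determine a sequence up to a scalar. Since
$\theta$ is an eigenvalue, the equation in row $D$ holds too. By \eqref{ceq}
again, $c_D=[D]$. \qed

\section{The classification}

We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
There is an absolute constant $D_0$ with the following property. Let $\G$ be a
bipartite distance-regular graph with vertex set $X$, valency $k\ge3$ and
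diameter $D\ge D_0$. Then the following are equivalent.
\begin{itemize}
\item[{\rm (i)}] For all $x\in X$, every irreducible $T(x)$-module with endpoint
$2$ is thin.
\item[{\rm (ii)}] For all $x\in X$, every irreducible $T(x)$-module is thin.
\item[{\rm (iii)}] $\G$ is the $D$-cube, the folded $2D$-cube, a doubled Odd graph
or a doubled Grassmann graph, or there is an integer $q\ge2$ such that
$c_i=(q^i-1)/(q-1)$ for $1\le i\le D$.
\end{itemize}
\end{theorem}
\proof
(i) $\Rightarrow$ (iii). If no $D_0$ exists, there is a sequence as in Notation
\ref{N2} in which no graph satisfies (iii). Passing to a subsequence, we may
assume that either all or none of the graphs $\Delta$ have a large clique. The
first case contradicts Theorem \ref{doubled}. The second contradicts Corollary
\ref{q01} or Theorem \ref{lastc}.

\smallskip\noindent
(iii) $\Rightarrow$ (ii). The cube, the folded cube and the graphs with
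$c_i=[i]$ are $Q$-polynomial \cite[Corollary 8.4.2, Section 9.2]{BCN}. Bipartite
$Q$-polynomial distance-regular graphs satisfy (ii) by \cite{Ca1}.

Let $\G$ be a doubled Grassmann graph and let $y,z\in\G_i(x)$. Then
$\dim y=\dim z$ and $\dim(x\cap y)=\dim(x\cap z)$. Up to a linear automorphism, a
triple of subspaces is determined by the dimensions of the subspaces, of their
intersections and of the sum of all three. So some automorphism of $\G$ fixes
$x$ and interchanges $y$ and $z$. The same holds for a doubled Odd graph, with
subsets in place of subspaces. In both cases $\Es_iT\Es_i$ consists of
symmetric matrices, so it is commutative. For an irreducible $T$-module $W$,
the space $\Es_iW$ is zero or an irreducible module for this algebra. Hence $W$
is thin.

\smallskip\noindent
(ii) $\Rightarrow$ (i). This is clear. \qed

\begin{corollary}
Let $\G$ be a $2$-thin bipartite distance-regular graph with $k\ge3$ and
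sufficiently large diameter. Then $T(x)$ has at most three irreducible modules
with endpoint $2$, up to isomorphism. It has three if and only if $\G$ is a
doubled Grassmann graph.
\end{corollary}
\proof
By Lemma \ref{curtin} we must count the distinct eigenvalues of $H$ on $U$. If
$\Delta$ has no large clique, there are at most two, by Lemma \ref{spectrum}.
Otherwise Theorem \ref{doubled} applies. Then the graph induced by $\Delta$ on
$\Sigma$ is the $q$-clique extension of an $[e+1]\times[e]$ grid, where
$q=c_3-1$ and $k=[e+1]$. After removing the eigenvalues of $H$ on $R\Es_1V$, we
are left with $q[e+1]-q$, $-q$ and, only if $q\ge2$, the eigenvalue $0$. \qed

\medskip\noindent
We finish by replacing ``bipartite'' with ``triangle-free''. The passage to the
bipartite double follows Collins \cite{Co2}.

\begin{corollary}
Let $\G$ be a distance-regular graph with $a_1=0$, $k\ge3$ and $D\ge D_0$. Assume
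that for all $x\in X$, every irreducible $T(x)$-module with endpoint at most $2$
is thin. Then $\G$ is an Odd graph or a folded $(2D+1)$-cube, or $\G$ is
bipartite and is listed in Theorem \ref{main}{\rm (iii)}.
\end{corollary}
\proof
We may assume $\G$ is not bipartite. Let $i$ be minimal with $a_i\ne0$, and
suppose $i<D$. Put $P=\Es_iA_{i-1}\Es_1$ and $Q=\Es_iA_{i+1}\Es_1$. Let $y,y'$ be
distinct vertices of $\G(x)$. Since $a_{i-1}=0$, the set
$\G_i(x)\cap\G_{i-1}(y)$ has exactly $p=p^2_{i-1,i+1}$ vertices in
$\G_{i+1}(y')$ and exactly $p^2_{i-1,i}$ vertices in $\G_i(y')$. So on
$\Es_1V$ we have $Q^tP=p(J-I)$ and $P^tP=aI+bJ$ with $a>0$, where $J$ is the
all-ones matrix. Equation \eqref{PQ} holds for these matrices, by the same
proof. It says that for $z\in\G_i(x)$, the function
$a\chi_{\G_{i+1}(z)}+p\chi_{\G_{i-1}(z)}$ is constant on $\G(x)$. This is
impossible, because $a_i$ and $b_i$ are nonzero. Hence $i=D$.

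The bipartite double of $\G$ is therefore an antipodal distance-regular graph
with diameter $2D+1$ and folded graph $\G$ \cite[Section 4.2D]{BCN}. Its
standard module is $V\otimes\CC^2$, and its dual idempotents are the tensor
products of the $\Es_i$ with the two coordinate projections of $\CC^2$. So if
$W$ is a thin $T$-module, then $W\otimes\CC^2$ is a thin module for the double.
As $W$ ranges over the irreducible $T$-modules with endpoint at most $2$, the
sum of these modules contains the subconstituents $0,1,2$ of the double. Hence
the double is $2$-thin. The only antipodal graphs in Theorem \ref{main}(iii) are
the cubes and the doubled Odd graphs, since $b_{D-1}>1$ for the others. The
result follows. \qed

\end{document}
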